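\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MA}{\mathsf{A}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Csol}{C_{\rm sol}}
\newcommand{\Op}{\operatorname{Op}_\hbar}
\newcommand{\WF}{\operatorname{WF}_\hbar}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Pc}{\Psi^{\rm comp}_\hbar}
\newcommand{\cR}{\mathcal{R}}
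\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\N}[1]{\|#1\|}
\newcommand{\T}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{The cost of solving the heterogeneous Helmholtz equation to fixed accuracy: $k^d$ for deterministic algorithms and $k^{d-1+o(1)}$ for randomised algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $hp$-FEM maintains accuracy for the Helmholtz equation in $\RR^d$ with a number of degrees of freedom proportional to $k^d$, where $k$ is the wavenumber. This was proved for constant coefficients in \cite{MeSa:10} and for smooth variable coefficients in \cite{LaSpWu:22}. These results count unknowns. They do not say how many operations are needed to compute an approximation, or whether $k^d$ is a barrier for all methods.

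This paper answers both questions for smooth nontrapping coefficients, arbitrary $L^2$ sources, and any $k$-independent tolerance on the error relative to the data. The deterministic cost is of exact order $k^d$, with no logarithmic factor. The randomised cost is $k^{d-1+o(1)}$: to reach tolerance $\eps$, it is necessary and sufficient to sample the source at order $\eps^{-2}k^{d-1}$ points. The upper bounds extend to trapping problems with polynomially bounded solution operator, with a term in the cost proportional to the norm of this operator. The randomised bound also holds for stable scattering problems whose refractive index contains an arbitrary $L^\infty$ fluctuation of size $k^{-1}$, even though the algorithm inspects only a fraction $O(k^{-1})$ of the wavelength-sized cells of such a medium.
\end{abstract}

\section{Introduction}

\subsection{Context}

We consider the heterogeneous Helmholtz equation
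\begin{equation}\label{eq:H}
\nabla\cdot(\MA\nabla u)+k^2nu=-f\quad\text{in }\RR^d
\end{equation}
with the Sommerfeld radiation condition
\begin{equation}\label{eq:src}
\partial_ru-\ri ku=o\big(r^{-(d-1)/2}\big)\quad\text{as }r:=|x|\to\infty.
\end{equation}
A bounded region contains $\sim k^d$ cubes of side one wavelength. Finite-element methods of fixed degree need more than $O(k^d)$ unknowns to remain accurate as $k\to\infty$; this is the pollution effect \cite{BaSa:00}. Melenk and Sauter \cite{MeSa:10}, \cite{MeSa:11} showed, for constant coefficients, that $O(k^d)$ unknowns suffice when the degree grows like $\log k$. Lafontaine, Spence, and Wunsch \cite{LaSpWu:22} proved the same for smooth $\MA$ and $n$, assuming that the solution operator is polynomially bounded in $k$. For later developments, see \cite{GaSp:25}, \cite{GaMeSp:26}.

The number of unknowns matters because it governs the cost of the computation, and much less has been proved about the cost itself. The closest results known to us are the following.
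\begin{itemize}
\item Nested dissection \cite{Ge:73} solves a problem on a grid of $\sim k^d$ points in $O(k^{3(d-1)})$ operations. The difficulties met by classical iterative methods are described in \cite{ErGa:12}.
\item Near-optimal behaviour is observed numerically for wave-ray multigrid \cite{BrLi:97}, sweeping preconditioners \cite{EnYi:11}, and ray-based frames \cite{St:10}. For Schwarz methods, $k$-explicit iteration counts are proved in \cite{GGGLS:24}, with the subdomain problems solved exactly.
\item For constant coefficients, multilevel versions of the fast multipole method \cite{Ro:90} apply the explicit Green's function to volume data at fixed accuracy in $O(k^d)$ operations. For analytic media without caustics, \cite{LiSoBuQi:23} combines an asymptotic Green's function with butterfly compression. The reported costs are $O(k^2\log^2k)$ when $d=2$ and $O(k^4)$ when $d=3$, and modifications are proposed there to make the latter quasi-linear.
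\item For sources concentrated in phase space near the characteristic set, spaces of dimension about $k^{d-1/2}$ suffice to approximate the solution \cite{ChDoIn:22}, \cite{ChInPr:26}. For general $L^2$ sources, the spaces in \cite{ChDoIn:22} have dimension $\sim k^d$.
\item For a fixed elliptic problem, Heinrich \cite{He:06} determined, up to logarithms, how much randomisation reduces the number of samples of $f$ needed as the tolerance tends to zero. That theory does not track a large parameter.
\end{itemize}
We know of no proof in the literature that \eqref{eq:H}, with variable coefficients and $d\geq2$, can be solved in $O(k^d)$ operations. Nor do we know of an algorithm that treats arbitrary sources in $o(k^d)$ operations, even for constant coefficients.

\subsection{Informal statement and discussion of the main results}

\paragraph{The main results.}
Suppose first that $\MA$ and $n$ are smooth and nontrapping; caustics are allowed. The solution operator is then bounded from $L^2(B_R)$ to $H^1_k(B_R)$, uniformly in $k$, where $B_R$ is the ball of radius $R$ about the origin. Given a fixed $\eps>0$, we seek $\widetilde u$ such that
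\begin{equation}\label{eq:goal}
\N{u-\widetilde u}_{H^1_k(B_R)}\leq\eps\N{f}_{L^2(B_R)}\quad\text{for every }f\in L^2(B_R).
\end{equation}
We prove the following.
\begin{itemize}
\item[(i)] A randomised algorithm achieves \eqref{eq:goal} in mean square using $O(\eps^{-2}k^{d-1})$ values of $f$ and $O(k^{d-1+\delta})$ operations, for any $\delta>0$ (Theorem \ref{thm:ran}).
\item[(ii)] A deterministic algorithm achieves \eqref{eq:goal} in $O(k^d)$ operations. Its output is a lowest-order finite-element function with a $k$-independent number of points per wavelength (Theorem \ref{thm:det}).
\item[(iii)] For small $\eps$, neither the order $\eps^{-2}k^{d-1}$ in (i) nor the order $k^d$ in (ii) can be improved (Theorem \ref{thm:low}).
\item[(iv)] The exponent $d-1$ is still achieved when $n$ is replaced by $n+q/k$ with $q\in L^\infty$, provided that the problem remains stable. A deterministic algorithm must inspect $q$ in $\gtrsim k^d$ places, even for plane-wave scattering (Theorem \ref{thm:rough} and Corollary \ref{cor:pw}).
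\end{itemize}
All operation counts include the $k$-dependent set-up.

\paragraph{Overview of the ideas behind the randomised algorithm.}
Let $\hbar:=k^{-1}$ and $P:=-\hbar^2\nabla\cdot(\MA\nabla\,\cdot)-n$. The analysis in \cite{LaSpWu:22} uses the fact that $P$ is elliptic at frequencies much larger than $k$. For the purpose of \eqref{eq:goal} we can discard much more: only the part of the spectrum of $P$ within $O(\hbar)$ of zero contributes. After splitting according to the direction of travel, a function in this part of the spectrum solves a one-way wave equation. Its traces on transversal hyperplanes are then bounded in $L^2$ with no loss in $k$.

By duality, if we replace $f$ by its suitably weighted values on a random lattice in a random hyperplane, then we obtain an unbiased estimate of this part of the solution, with variance bounded independently of $k$. Averaging over $O(\eps^{-2})$ hyperplanes gives \eqref{eq:goal}.

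\paragraph{Propagating the sampled source.}
We approximate the solution operator by a weighted sum of powers of one contraction $W$, a smooth average of the propagator $\re^{-\ri tP/\hbar}$ over a short time interval. The volume integral that links two factors of $W$ can be replaced, with error $O(\hbar^\infty)$, by a sum over only $O(k^\delta)$ hyperplanes (Lemma \ref{lem:quad}). Each application of $W$ then consists of oscillatory sums in $d-1$ variables. The times involved are short, so caustics cause no difficulty. Since $W$ is a contraction, the iteration is stable for polynomially many steps, and this allows us to treat trapping.

\paragraph{Why the deterministic cost contains no logarithm.}
The deterministic algorithm performs the propagation above between $O(k^{1-\delta_0})$ hyperplanes, where $\delta_0>0$. It fills in the remaining grid planes by repeated bisection. A step across $2^l$ planes costs $O(l+1)$ operations per point, but only a fraction $2^{-l-1}$ of the planes require such a step. The total work is therefore $k^d$ times the convergent series $\sum_l(l+1)2^{-l}$. The adjoint procedure compresses the source.

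\paragraph{Ideas taken from earlier work.}
The oscillatory sums are evaluated by the butterfly algorithm \cite{MiBo:96}, \cite{CaDeYi:09}; we include a short proof for smooth phases. Moving a wave from plane to plane with this algorithm is the basis of the fast Huygens sweeping method \cite{LuQiBu:14}. Reducing a semiclassical problem to transversal sections goes back to \cite{Bo:92}; see also \cite{NoSjZw:11}. The steps in the bisection are phase shifts in the sense of \cite{Ga:78}. Lemma \ref{lem:damp} uses a resolvent identity of Vodev \cite{Vo:14}. The lower bounds use the standard adversary and average-case arguments of information-based complexity \cite{TrWaWo:88}.

\paragraph{What is not proved.}
The bound \eqref{eq:goal} is weaker than quasioptimality, and we do not solve the linear system of the $hp$-FEM. The bound gives a small relative error when $\N{u}_{H^1_k}\gtrsim\N{f}_{L^2}$, and for plane-wave scattering. Some restriction of this kind is unavoidable in (i), since Theorem \ref{thm:low} shows that randomised algorithms also need $\gtrsim k^d$ samples once $\eps\lesssim k^{-1/2}$. We do not treat obstacles. The constants are large and not explicit, and we make no claim about practical efficiency.

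\paragraph{Outline of the paper.}
The problem and the model of computation are specified in \S\ref{sec:form}, and the results are stated in \S\ref{sec:results}. The tools from semiclassical analysis are collected in \S\ref{sec:recap}. In \S\ref{sec:core} we construct the propagation algorithm used in all the upper bounds. The randomised, deterministic, and lower bounds are proved in \S\ref{sec:ran}, \S\ref{sec:det}, and \S\ref{sec:low}, respectively. Rough media are treated in \S\ref{sec:rough}.

\section{Formulation of the problem}\label{sec:form}

\subsection{The boundary value problem}

\begin{assumption}[The coefficients]\label{ass:1}
We have $d\geq2$ and $0<R_0<R$. The matrix function $\MA\in C^\infty(\RR^d)$ is real, symmetric, and positive definite, the function $n\in C^\infty(\RR^d)$ is positive, and $\MI-\MA$ and $1-n$ have compact support in $B_{R_0}$.
\end{assumption}

This assumption holds throughout. For compactly supported $f\in L^2$, the problem \eqref{eq:H}--\eqref{eq:src} has a unique solution in $H^2_{\rm loc}$. Functions on a ball are extended by zero, and
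\[
\N{v}^2_{H^1_k(B_R)}:=\N{\nabla v}^2_{L^2(B_R)}+k^2\N{v}^2_{L^2(B_R)}.
\]

\subsection{The behaviour of the solution operator for large $k$}

\begin{definition}[$\Csol$ and admissible pairs]
Let $\Csol(k)$ be the norm of the map $f\mapsto u$ from $L^2(B_{R+2})$ to $H^1_k(B_{R+2})$. Fix $M>0$ for the rest of the paper. The pair $(k,\rho)$ is \emph{admissible} if
\[
\max\{1,\Csol(k)\}\leq\rho\leq k^M.
\]
\end{definition}

The existence of such a $\rho$ is the polynomial-boundedness hypothesis of \cite{LaSpWu:22}. If the problem is nontrapping, i.e.~all rays leave every bounded set, then $\rho$ can be taken independent of $k$ \cite{Va:75}, \cite{Bu:02}. For hyperbolic trapping under a pressure condition, one can take $\rho\sim\log k$ \cite{NoZw:09}. Polynomial bounds at most wavenumbers under arbitrary trapping are proved in \cite{LaSpWu:21}.

\subsection{The model of computation}\label{sec:model}

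We use the real-number model. Each of the following is one \emph{operation}: an arithmetic operation, a comparison, an integer part, a square root, a complex exponential, a logarithm, an evaluation of $\MA$ or $n$ at a point, and a query of the data. A randomised algorithm may also draw a uniform random number at unit cost. The inputs include $k$ and $\rho$. Finitely many $k$-independent constants may be built into an algorithm.

\begin{definition}[Local queries]
An \emph{$L$-local query} of $f$ specifies a closed set of diameter at most $L/k$ and returns the restriction of $f$ to that set.
\end{definition}

Our lower bounds allow arbitrary $L$-local queries, chosen adaptively. Our algorithms use only point values, or averages over cubes of side $\sim k^{-1}$. Point values are taken only at random points with absolutely continuous distributions, so they are well defined for $f\in L^2$.

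A smooth $k$-independent function on a compact set is called \emph{computable} if, for all $N,\delta>0$, its value at any point can be found with error $k^{-N}$ in $O(k^\delta)$ operations. Computability is preserved by algebraic operations and composition. It is also preserved by differentiation (use difference quotients), by solving ordinary differential equations on bounded intervals (use a Runge--Kutta method of high fixed order), and by local use of the implicit function theorem (use $O(\log k)$ steps of a contraction). All our smooth cut-off functions are given by explicit formulae in terms of the function $t\mapsto\re^{-1/t}$.

\section{Statement of the main results}\label{sec:results}

\begin{theorem}[Randomised solution in sublinear time]\label{thm:ran}
There exists $C_1>0$ such that the following is true. Given $\eps\in(0,1)$ and $\delta,N>0$, there exist $C_2,k_0>0$ and a randomised algorithm with the following properties, for all admissible $(k,\rho)$ with $k\geq k_0$ and all $f\in L^2(B_R)$.

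(i) It evaluates $f$ at no more than $C_1\eps^{-2}k^{d-1}$ points and performs at most $C_2\,\rho\,k^{d-1+\delta}$ operations.

(ii) It returns the coefficients of a function $\widetilde u$ in a family of at most $C_2k^{d-1+\delta}$ smooth functions that do not depend on $f$, and
\begin{equation}\label{eq:ran}
\Big(\mathbb E\,\N{u-\widetilde u}^2_{H^1_k(B_R)}\Big)^{1/2}\leq\eps\,\rho\,\N{f}_{L^2(B_R)}.
\end{equation}

(iii) From these coefficients, the values of $\widetilde u$ at any $I$ points of $B_R$ lying in a hyperplane can be computed in at most $C_2k^\delta(k^{d-1}+I)$ operations. The largest error in these values has root mean square at most $k^{-N}\N{f}_{L^2(B_R)}$.
\end{theorem}

\begin{theorem}[Deterministic solution in linear time]\label{thm:det}
Given $\eps\in(0,1)$ and $\delta>0$, there exist $\alpha,C_3,k_0>0$ and a deterministic algorithm with the following property. Let $(k,\rho)$ be admissible with $k\geq k_0$, let $f\in L^2(B_R)$, and let $h:=\alpha/k$. From the averages of $f$ over the cubes of side $h$ centred at $h\ZZ^d$, the algorithm computes the nodal values of a continuous piecewise-multilinear function $\widetilde u$ on the grid $h\ZZ^d$ such that
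\[
\N{u-\widetilde u}_{H^1_k(B_R)}\leq\eps\,\rho\,\N{f}_{L^2(B_R)}.
\]
The number of operations is at most $C_3\big(k^d+\rho\,k^{d-1+\delta}\big)$.
\end{theorem}

In particular, the cost is $O(k^d)$ whenever $\rho\leq k^{1-\delta}$. This includes all nontrapping problems, as well as the trapping problems of \cite{NoZw:09}.

\begin{theorem}[Lower bounds]\label{thm:low}
Given $L>0$, there exist $c,\eps_0,k_0>0$ such that the following statements hold for $k\geq k_0$ and $0<\eps\leq\eps_0$.

(i) A deterministic algorithm that accesses $f$ by $L$-local queries and achieves \eqref{eq:goal} makes at least $ck^d$ queries in the worst case.

(ii) A randomised algorithm that accesses $f$ by $L$-local queries and achieves \eqref{eq:goal} in root mean square makes at least $c\min\{\eps^{-2}k^{d-1},k^d\}$ queries in the worst case.
\end{theorem}

\begin{remark}[The complexity of nontrapping problems]
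Theorem \ref{thm:low} restricts neither the form of the output nor the work done between queries. For nontrapping problems $\rho$ is a constant. Thus, for fixed small $\eps$ and $k\to\infty$, the deterministic cost is of exact order $k^d$, the randomised number of samples is of exact order $\eps^{-2}k^{d-1}$, and the infimum of the exponents of $k$ in the randomised cost is $d-1$.
\end{remark}

In the next result the medium itself may vary arbitrarily from one wavelength to the next. A fluctuation of size $k^{-1}$ in $n$ can change the solution at leading order, and scattering of all orders must be taken into account.

\begin{theorem}[Rough media in sublinear time]\label{thm:rough}
Given $\eps\in(0,1)$, $\delta,N>0$, and $\rho_0\geq1$, there exist $C_4,k_0>0$ and a randomised algorithm with the following property. Let $k\geq k_0$ with $\Csol(k)\leq\rho_0$, and let $q\in L^\infty(B_{R_0})$ with $\N{q}_{L^\infty}\leq\rho_0$. Suppose that
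\begin{equation}\label{eq:Hq}
\nabla\cdot(\MA\nabla u)+k^2(n+q/k)u=-f,
\end{equation}
with \eqref{eq:src}, is uniquely solvable, with solution operator of norm at most $\rho_0$ from $L^2(B_R)$ to $H^1_k(B_R)$. Then, using at most $C_4k^{d-1}$ point values of $f$ and $q$ and at most $C_4k^{d-1+\delta}$ operations, the algorithm returns a function $\widetilde u$ that satisfies \eqref{eq:goal} in root mean square. This function is represented and evaluated as in Theorem \ref{thm:ran}.
\end{theorem}

Let $u^I(x):=\re^{\ri kx\cdot a}$ with $|a|=1$. The plane-wave scattering problem is to find $u$ solving \eqref{eq:Hq} with $f=0$ such that $u-u^I$ satisfies \eqref{eq:src}.

\begin{corollary}[Relative error for plane-wave scattering]\label{cor:pw}
(i) Under the assumptions of Theorem \ref{thm:rough}, the plane-wave scattering problem can be solved with root-mean-square relative error at most $\eps$ in $H^1_k(B_R)$, using $O(k^{d-1})$ values of $q$ and $O(k^{d-1+\delta})$ operations.

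(ii) Let $\MA=\MI$ and $n=1$, and let $L>0$. For each sufficiently small $t>0$, there exist $\eps_0,c>0$ such that the following holds for large $k$. A deterministic algorithm that accesses $q$ by $L$-local queries, and has relative error at most $\eps_0$ for all real $q$ with $\N{q}_{L^\infty}\leq t$, makes at least $ck^d$ queries in the worst case.
\end{corollary}

\section{Recap of relevant results from semiclassical analysis}\label{sec:recap}

\paragraph{Notation.}
We write $\hbar:=k^{-1}$ and $m:=d-1$. The norm and inner product of $L^2$ carry no subscript. The space $H^s_\hbar$ has the norm $\N{(1-\hbar^2\Delta)^{s/2}v}$. On a ball we set $\N{v}_{H^1_\hbar(B_R)}:=\hbar\N{v}_{H^1_k(B_R)}$. Let
\[
P:=-\hbar^2\nabla\cdot(\MA\nabla\,\cdot)-n,\qquad Z:=P/\hbar,\qquad U(t):=\re^{-\ri tZ}.
\]
The operator $P$ is self-adjoint, and its graph norm is uniformly equivalent to the $H^2_\hbar$ norm. Its principal symbol is $p(x,\xi)=\MA(x)\xi\cdot\xi-n(x)$, with Hamiltonian flow $\varphi_t$. The operators $Z_0$ and $U_0(t)$ are defined in the same way with $\MA=\MI$ and $n=1$.

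\paragraph{Pseudodifferential operators.}
We use the quantisation
\[
\Op(a)v(x):=(2\pi\hbar)^{-d}\iint\re^{\ri(x-y)\cdot\xi/\hbar}a(x,\xi)v(y)\,\rd y\,\rd\xi,
\]
together with the classes $\Psi^s_\hbar$ and the operator wavefront set $\WF$; see \cite{Zw:12}, \cite[Appendix E]{DyZw:19}. An operator is \emph{residual} if it is $O(\hbar^N)$ from $H^{-N}_\hbar$ to $H^N_\hbar$ for all $N$. The class $\Pc$ consists of operators that equal $\Op(a)$ up to a residual term, with $a$ bounded in $C^\infty$ and supported in a fixed compact set. Unless other spaces are named, $O(\hbar^\infty)$ refers to the operator norm on $L^2$.

\begin{theorem}[Calculus, ellipticity, and Egorov's theorem {\cite[Chapters 4 and 11]{Zw:12}, \cite[Appendix E]{DyZw:19}}]\label{thm:calc}
The following statements hold, uniformly over bounded families of symbols.

(i) Principal symbols multiply under composition and are conjugated under adjoints. An element of $\Pc$ with zero principal symbol belongs to $\hbar\Pc$. We have $\WF(XY)\subset\WF(X)\cap\WF(Y)$, and an element of $\Pc$ with empty wavefront set is residual. If $X\in\Pc$, then $X:L^2\to H^s_\hbar$ is uniformly bounded for all $s$, and $[Z,X]\in\Pc$ with $\WF([Z,X])\subset\WF(X)$.

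(ii) If $X\in\Psi^0_\hbar$ and $Y\in\Psi^s_\hbar$ is elliptic on $\WF(X)$, then $X=YX_1=X_2Y$ up to residual terms, where $X_1,X_2\in\Psi^{-s}_\hbar$ have wavefront sets in $\WF(X)$. If $X\in\Pc$, then $X_1,X_2\in\Pc$.

(iii) If $X\in\Pc$ and $t$ is bounded, then $U(t)XU(-t)\in\Pc$, with wavefront set $\varphi_t(\WF(X))$.
\end{theorem}

\begin{theorem}[The WKB parametrix {\cite[\S10.2]{Zw:12}}]\label{thm:wkb}
Let $b\in C_c^\infty(\RR^{2d})$. For small $|t|$, the kernel of $U(t)\Op(b)$ is, up to a residual term,
\begin{equation}\label{eq:wkb}
(2\pi\hbar)^{-d}\int\re^{\ri(S(t,x,\xi)-y\cdot\xi)/\hbar}a(t,x,\xi;\hbar)\,\rd\xi.
\end{equation}
Here $\partial_tS+p(x,\partial_xS)=0$ and $S(0,x,\xi)=x\cdot\xi$. The terms of the expansion $a\sim\sum_l\hbar^la_l$ solve transport equations along the flow and are supported where $(\partial_\xi S,\xi)\in\supp b$.
\end{theorem}

\paragraph{Resolvents.}
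For $\operatorname{Im}z>0$, let $\cR(z):=(Z-z)^{-1}$ and $\cR_0(z):=(Z_0-z)^{-1}$. Let $\chi\in C_c^\infty$. By the limiting absorption principle, $\chi\cR(z)\chi$ has a norm limit $\chi\cR(0)\chi:L^2\to H^1_\hbar$ as $z\to0$, and the solution of \eqref{eq:H}--\eqref{eq:src} is given by
\begin{equation}\label{eq:ku}
ku=\cR(0)f.
\end{equation}
For small $\hbar$, the free cut-off resolvent $\chi\cR_0(z)\chi:L^2\to H^1_\hbar$ extends holomorphically to $|z|<1$ and is bounded there uniformly in $\hbar$; see \cite{Va:75}, \cite{Bu:02}.

\paragraph{Lattices.}
Let $h=\alpha\hbar$ with $0<\alpha\leq1$. The scaled Sobolev inequality on cubes of side $h$ gives
\begin{equation}\label{eq:lat}
\N{w}_h^2:=h^m\sum_{y\in y_0+h\ZZ^m}|w(y)|^2\leq C\N{w}^2_{H^m_\hbar(\RR^m)}\quad\text{for all }y_0\in\RR^m.
\end{equation}
Let $I_0w$ and $I_1w$ be the piecewise-constant and piecewise-multilinear interpolants of $w$ at $h\ZZ^d$, the former on the cubes centred at these points. The same inequality and Taylor's theorem give
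\begin{equation}\label{eq:interp}
\N{w-I_0w}+\N{w-I_1w}_{H^1_\hbar}\leq C\alpha\N{w}_{H^{d+2}_\hbar}.
\end{equation}

\section{Reduction to $O(k^{d-1+\delta})$ unknowns}\label{sec:core}

\subsection{Step 0: Conventions}

We fix $\chi_0,\chi_1,\chi_2\in C_c^\infty(\RR^d;[0,1])$, supported in $B_{R+1}$, $B_{R+2}$, $B_{R+4}$ and equal to one near the closures of $B_R$, $B_{R+1}$, $B_{R+3}$, respectively.

The construction depends on a small $k$-independent time step $\tau$, which is later chosen proportional to $\eps$. In this section and in \S\ref{sec:ran}, constants $C$ are independent of $\tau$, $\hbar$, and $\rho$. Constants $C_\tau$, and those implied by $O(\cdot)$, may depend on $\tau$ and on the other $k$-independent parameters. We always assume that $(k,\rho)$ is admissible and that $\hbar$ is sufficiently small in terms of these parameters.

\subsection{Step 1: The solution operator as a sum of powers of a contraction}

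\begin{lemma}[Adding a small absorption]\label{lem:damp}
Let $F(z):=\chi_1\cR(z)\chi_1$ and $\gamma:=\tau/\rho$. If $\tau$ is sufficiently small, then $\N{F(\ri\gamma)-F(0)}_{L^2\to H^1_\hbar}\leq C\tau\rho$.
\end{lemma}

\begin{proof}
Let $\theta:=1-\chi_0$ and $Y:=[Z_0,\theta]$. Then $Y=\chi_1Y\chi_1$ is uniformly bounded from $H^1_\hbar$ to $L^2$. Since $Z=Z_0$ near $\supp\theta$, for $z,z'$ in the upper half-plane we have
\[
\theta\cR(z')=\cR_0(z')\big(\theta+Y\cR(z')\big),\qquad\cR(z)\theta=\big(\theta-\cR(z)Y\big)\cR_0(z).
\]
Insert $1=(1-\theta^2)+\theta^2$ between the factors in $\cR(z)-\cR(z')=(z-z')\cR(z)\cR(z')$, multiply by $\chi_1$ on both sides, and let $z'\to0$. With $F_0:=\chi_1\cR_0\chi_1$, this gives
\[
F(z)-F(0)=zF(z)(1-\theta^2)F(0)+\big(\theta-F(z)Y\big)\big(F_0(z)-F_0(0)\big)\big(\theta+YF(0)\big).
\]
In the norm $L^2\to H^1_\hbar$ we have $\N{F(0)}\leq C\rho$ by \eqref{eq:ku}, and $\N{F_0(\ri\gamma)-F_0(0)}\leq C\gamma$ by Cauchy's estimate. The finite number $X:=\N{F(\ri\gamma)-F(0)}$ therefore satisfies $X\leq C\gamma\rho(\rho+X)=C\tau(\rho+X)$, and the result follows.
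\end{proof}

Fix $\kappa\in C_c^\infty((1/2,3/2))$ with $\kappa\geq0$ and $\int\kappa=\int t\kappa(t)\,\rd t=1$, and let $\widehat\kappa(\sigma):=\int\kappa(t)\re^{-\ri t\sigma}\rd t$. We define
\begin{equation}\label{eq:WG}
W:=\widehat\kappa(\tau Z)=\int\kappa(t)U(\tau t)\,\rd t,\qquad G:=\ri\tau\sum_{l=2}^J\re^{-\beta l}W^l,
\end{equation}
where $\beta:=\tau\gamma$ and $J:=\lceil\beta^{-1}\log\beta^{-1}\rceil$. Then $\N W\leq1$, $\N{Z^NW}=O(1)$ for each $N$, and $J=O(\rho\log k)$.

\begin{lemma}[$G$ approximates the solution operator]\label{lem:G}
We have
\begin{equation}\label{eq:Gapprox}
\N{\chi_1(\cR(0)-G)\chi_1}_{L^2\to H^1_\hbar}\leq C\tau\rho,
\end{equation}
\begin{equation}\label{eq:Gbounds}
\N{\chi_1G\chi_1}\leq C\rho,\qquad\N G\leq C\rho/\tau,\qquad\N{ZG}\leq C,\qquad\N{Z^2G}\leq C_\tau.
\end{equation}
\end{lemma}

\begin{proof}
Write $G=g(Z)$. We claim that, for real $z$ and $\sigma:=\tau z$,
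\begin{equation}\label{eq:g}
\big|g(z)-(z-\ri\gamma)^{-1}\big|\leq C\tau(1+|\sigma|)^{-1}.
\end{equation}
Extending the sum in \eqref{eq:WG} to all $l\geq1$ changes $g$ by at most $2\tau|\widehat\kappa(\sigma)|$. It therefore suffices to compare
\[
\frac{\ri\tau\,\widehat\kappa(\sigma)}{\re^\beta-\widehat\kappa(\sigma)}\qquad\text{with}\qquad\frac1{z-\ri\gamma}=\frac{\ri\tau}{\beta+\ri\sigma}.
\]
For small $\sigma$ we have $\re^\beta-\widehat\kappa(\sigma)=\beta+\ri\sigma+O(\beta^2+\sigma^2)$, so the difference is at most $C\tau$. For $\sigma$ bounded away from zero, $|\widehat\kappa(\sigma)|$ is bounded away from one and decays rapidly, so both terms are at most $C\tau/|\sigma|$. This proves \eqref{eq:g}.

Since $|\hbar z|\leq|\sigma|$, the spectral theorem gives $\N{G-\cR(\ri\gamma)}_{L^2\to H^2_\hbar}\leq C\tau$. With Lemma \ref{lem:damp}, this proves \eqref{eq:Gapprox} and the first bound in \eqref{eq:Gbounds}. The second and third bounds follow from \eqref{eq:g}. The fourth follows from the third for $|z|\leq1$, and from $|g|\leq\tau|\widehat\kappa|^2/(1-|\widehat\kappa|)$ for $|z|\geq1$.
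\end{proof}

For $v\in H^2$ and $e\in L^2$, let
\[
\T v:=\N{\chi_1v}+\N{Zv}+\hbar^{M+1}\N v,\qquad\N e_*:=\sup_{\T v\leq1}|\langle e,v\rangle|.
\]
The bounds \eqref{eq:Gbounds} also hold for $G^*$. They imply that
\begin{equation}\label{eq:dual}
\T{G\chi_1e}\leq C\rho\N e,\qquad\N{\chi_1Ge}+\hbar^{M+1}\N{Ge}\leq C\rho\N e_*,\qquad\T{Ge}\leq C_\tau\rho\N e_*.
\end{equation}
The first inequality is immediate. For the other two, test $e$ against $v=G^*\chi_1w$, $v=\hbar^{M+1}G^*w$, and $v=ZG^*w$ with $\N w=1$. These satisfy $\T v\leq C\rho$, $\T v\leq C$, and $\T v\leq C_\tau$, respectively.

\subsection{Step 2: Splitting into one-way waves}

On the set $\{|p|\leq\frac12\min n\}$, the variable $\xi$ is bounded and $\partial_\xi p=2\MA\xi$ is bounded away from zero. For the $2d$ indices $j=(i,\pm)$, let
\[
\Omega_j:=\{(x,\xi):|p|<c_1,\ \pm\partial_{\xi_i}p>c_0\}.
\]
We choose $c_0$, and then $c_1$, so small that these sets cover $\{|p|<c_1\}$ and $8c_1\sup|\MA|\leq c_0^2$. We choose real $b_j,\widetilde b_j\in C_c^\infty(\Omega_j)$ such that $b:=\sum_jb_j$ equals one near $\{p=0,\,|x|\leq R+4\}$ and $\widetilde b_j=1$ near $\supp b_j$. Let
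\[
E_j:=\Op(\chi_0b_j),\qquad E:=\sum_jE_j,\qquad\Theta_j':=\Op(\chi_2b_j),\qquad\Theta_j:=\Op(\widetilde b_j).
\]
Since $E_j(1-\chi_1)$ and $E_j^*(1-\chi_1)$ are residual, for each $s$ we have
\begin{equation}\label{eq:Ebound}
\N{E_jv}_{H^s_\hbar}+\N{E_j^*v}_{H^s_\hbar}\leq C\big(\N{\chi_1v}+\hbar^{M+1}\N v\big).
\end{equation}

Let $\chi\in\{\chi_0,\chi_2\}$. Every power $P^N$ is elliptic on the wavefront set of $\chi-\Op(\chi b)$, and $P^NW=O(\hbar^N)$. By Part (ii) of Theorem \ref{thm:calc},
\begin{equation}\label{eq:shell}
\big(\chi-\Op(\chi b)\big)W=O(\hbar^\infty)_{L^2\to H^1_\hbar},\qquad W\big(\chi-\Op(\chi b)\big)=O(\hbar^\infty).
\end{equation}
Since $J$ is polynomially bounded, it follows that $\chi_0G\chi_0=EGE+O(\hbar^\infty)_{L^2\to H^1_\hbar}$. Hence, by \eqref{eq:ku} and \eqref{eq:Gapprox},
\begin{equation}\label{eq:EGE}
\N{ku-EGEf}_{H^1_\hbar(B_R)}\leq C\tau\rho\N f\quad\text{for all }f\in L^2(B_R).
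\end{equation}

\paragraph{The one-way equation.}
Whenever we consider a single index $j$, we take $j=(1,+)$ and write $x=(s,y)$ and $\xi=(\xi_1,\eta)$ with $y,\eta\in\RR^m$. The other indices are treated in the same way.

The symbol $p$ is quadratic in $\xi_1$. Its discriminant $(\partial_{\xi_1}p)^2-4\MA_{11}p$ depends only on $(x,\eta)$, exceeds $c_0^2/2$ on $\Omega_j$, and tends to $-\infty$ as $|\eta|\to\infty$. Let $\lambda(x,\eta)$ be the larger root of $p$, multiplied by a smooth function of the discriminant that equals one above $c_0^2/2$ and vanishes below $c_0^2/4$. Then $\lambda$ is real, has bounded derivatives, can be evaluated in $O(1)$ operations, and
\begin{equation}\label{eq:factor}
p=p_1\cdot(\xi_1-\lambda)\quad\text{on }\Omega_j,\qquad\text{with }p_1\text{ smooth and }p_1\geq c_0/2.
\end{equation}
Fix $\Xi$ such that $|\xi|<\Xi$ on all the sets $\Omega_j$ and $|\eta|<\Xi$ on the supports of all the functions $\lambda$. Let $\Pi$ be a smooth semiclassical Fourier multiplier whose symbol equals one for $|\xi|\leq\Xi$ and vanishes for $|\xi|\geq\Xi+1$. Let $\alpha_0:=(\Xi+1)^{-1}$. Finally, let $\Lambda(s)$ be the quantisation of $\lambda(s,\cdot,\cdot)$ on $\RR^m$.

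\begin{lemma}[One-way equation and trace bound]\label{lem:trace}
Let $X\in\{E_j,E_j^*\}$, $v\in H^2$, and $w:=\Pi Xv$. Then
\begin{equation}\label{eq:oneway}
-\ri\hbar\partial_sw=\Lambda(s)w+\hbar r,\qquad\text{where}\quad\N w_{H^m_\hbar}+\N r_{H^m_\hbar}\leq C\T v.
\end{equation}
Moreover, for every lattice as in \eqref{eq:lat},
\begin{equation}\label{eq:trace}
\sup_s\N{w(s,\cdot)}_h+\sup_s\N{(Xv)(s,\cdot)}_h\leq C\T v.
\end{equation}
\end{lemma}

\begin{proof}
Because of the factor $\Pi$, the operator $(-\ri\hbar\partial_s-\Lambda)\Pi$ is a pseudodifferential operator on $\RR^d$. By \eqref{eq:factor} and Part (i) of Theorem \ref{thm:calc},
\[
(-\ri\hbar\partial_s-\Lambda)\Pi X=\Op(\chi_0b_j/p_1)P+\hbar X_1,
\]
where $X_1\in\Pc$ has wavefront set in $\supp(\chi_0b_j)$. Thus $r=\Op(\chi_0b_j/p_1)Zv+X_1v$. Since $X_1(1-\chi_1)$ is residual, \eqref{eq:oneway} follows.

As $\lambda$ is real, $\Lambda(s)-\Lambda(s)^*=O(\hbar)$ on $L^2(\RR^m)$. Therefore
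\[
\Big|\frac{\rd}{\rd s}\N{w(s)}^2_{L^2(\RR^m)}\Big|\leq C\N{w(s)}^2_{L^2(\RR^m)}+\N{r(s)}^2_{L^2(\RR^m)}.
\]
Integrating gives $\sup_s\N{w(s)}_{L^2(\RR^m)}\leq C\T v$. The function $w(s)$ has semiclassical frequencies bounded by $\Xi+1$, so \eqref{eq:lat} gives the bound on $w$ in \eqref{eq:trace}. The bound on $Xv$ follows because $(1-\Pi)X$ is residual.
\end{proof}

\subsection{Step 3: Discarding the waves that have left}

\begin{lemma}\label{lem:return}
Uniformly for $1\leq l\leq J$, we have $\chi_1W^l\chi_1=\chi_1(W\chi_2)^{l-1}W\chi_1+O(\hbar^\infty)$.
\end{lemma}

\begin{proof}
By telescoping, and since $\chi_2\chi_1=\chi_1$, the difference is a sum of fewer than $J$ terms of the form
\begin{equation}\label{eq:tele}
\chi_1W^{l_1}(1-\chi_2)(W\chi_2)^{l_2}\chi_1,\qquad l_1,l_2\geq1.
\end{equation}
Let $\mathcal O_\pm$ be the set of $(x,\xi)$ with $\xi\neq0$ such that $|x\pm t\xi|>R+2$ for all $t\geq0$. These two open sets cover $\{|x|\geq R+3,\ \xi\neq0\}$. By \eqref{eq:shell}, Egorov's theorem, and a microlocal partition of unity,
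\[
(1-\chi_2)W\chi_2=(Y_++Y_-)W\chi_2+O(\hbar^\infty),
\]
where $Y_\pm=\Op(a_\pm)^*$ and $a_\pm$ is bounded in $C^\infty$ and supported in a fixed compact subset of $\mathcal O_\pm$.

The kernel of $U_0(t)Y_+$ has phase $(x-x')\cdot\xi-t(|\xi|^2-1)$. For $|x|\leq R+2$, $(x',\xi)\in\supp a_+$, and $t\geq0$, its $\xi$-gradient satisfies $|x-x'-2t\xi|\geq c(1+t)$. Integration by parts shows that $\chi_1U_0(t)Y_+$ is $O(\hbar^\infty(1+t)^{-2})$ from $L^2$ to $H^2_\hbar$. Duhamel's formula
\[
U(t)Y_+=U_0(t)Y_+-\ri\int_0^tU(t-t')(Z-Z_0)\chi_1U_0(t')Y_+\,\rd t'
\]
then gives $\chi_1U(t)Y_+=O(\hbar^\infty)$, uniformly for $t\geq0$. Since $W^{l_1}$ is an average of such $U(t)$, the contribution of $Y_+$ to \eqref{eq:tele} is $O(\hbar^\infty)$, uniformly in $l_1$ and $l_2$.

The backward trajectories from $\supp a_-$ never meet $\supp\chi_1$, and they stay outside $\supp\chi_2$ after a fixed time $T_0$. Fix an integer $l_*>2T_0/\tau$. Each factor $W$ propagates for a time between $\tau/2$ and $3\tau/2$. Egorov's theorem therefore gives $Y_-(W\chi_2)^{l_2}\chi_1=O(\hbar^\infty)$ for $l_2\leq l_*$, and also $Y_-(W\chi_2)^{l_*}=O(\hbar^\infty)$. Since $\N{W\chi_2}\leq1$, the contribution of $Y_-$ is also uniformly $O(\hbar^\infty)$.
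\end{proof}

\subsection{Step 4: Quadrature on $O(k^\delta)$ hyperplanes}

Fix $\delta\in(0,1)$. For $j=(1,+)$, let
\[
\Gamma_j:=\hbar^\delta\ZZ\times\alpha_0\hbar\ZZ^m,
\]
and let $\mu_j$ be the counting measure on $\Gamma_j$ multiplied by the volume of a lattice cell. For $j=(i,\pm)$, the spacing $\hbar^\delta$ is in the $i$th coordinate. We define sampling and synthesis operators by
\[
\cM v:=\big(\Theta_j'v|_{\Gamma_j\cap B_{R+4}}\big)_j,\qquad\cS c:=\sum_j\Theta_j(c_j\mu_j),\qquad Q:=\cS\cM=\sum_j\Theta_j\mu_j\Theta_j'.
\]
The vectors $c$ have $O(k^{m+\delta})$ entries. From the kernels of $\Theta_j'$ and $\Theta_j$, the operators $\cM:L^2\to\ell^\infty$ and $\cS:\ell^\infty\to L^2$ have norms $O(\hbar^{-d/2})$.

\begin{lemma}[Quadrature between two factors of $W$]\label{lem:quad}
$WQW=W\chi_2W+O(\hbar^\infty)$.
\end{lemma}

\begin{proof}
By Poisson summation, $\mu_j=\sum_\zeta\re^{\ri\zeta\cdot x}$, where $\zeta$ runs over the dual lattice of $\Gamma_j$. The terms with $\zeta=0$ give $\sum_j\Theta_j\Theta_j'=\Op(\chi_2b)+O(\hbar^\infty)$, and so contribute $W\chi_2W+O(\hbar^\infty)$ by \eqref{eq:shell}. We show that the other terms sum to $O(\hbar^\infty)$.

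\emph{The terms with $|\hbar\zeta|>2\Xi+2$.} The operator $\Theta_j$ annihilates frequencies $|\xi|\geq\Xi$, and $(1-\Pi)\Theta_j'$ is residual. Hence $\Theta_j\re^{\ri\zeta\cdot x}\Theta_j'=O(\hbar^N|\hbar\zeta|^{-N})$ for all $N$, and these terms sum to $O(\hbar^\infty)$.

\emph{The remaining terms.} Since $2\pi/\alpha_0>2\Xi+2$, these have $\zeta=(\zeta_1,0)$ with $0\neq\zeta_1\in2\pi\hbar^{-\delta}\ZZ$ and $\vartheta:=\hbar\zeta_1$ bounded. We have $\Theta_j\re^{\ri\zeta\cdot x}\Theta_j'=\re^{\ri\zeta\cdot x}X$, where $X\in\Pc$ uniformly in $\vartheta$ and
\begin{equation}\label{eq:WFX}
\WF(X)\subset\big\{(x,\xi)\in\supp b_j:(x,\xi_1+\vartheta,\eta)\in\supp\widetilde b_j\big\}.
\end{equation}
Write $\re^{-\ri\zeta\cdot x}P\re^{\ri\zeta\cdot x}=P+\vartheta Y_\vartheta$. Since $p$ is quadratic in $\xi$, the first-order operator $Y_\vartheta$ has principal symbol
\[
\tfrac12\big(\partial_{\xi_1}p(x,\xi_1,\eta)+\partial_{\xi_1}p(x,\xi_1+\vartheta,\eta)\big),
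\]
which exceeds $c_0$ on the set in \eqref{eq:WFX}. Any $X\in\Pc$ satisfying \eqref{eq:WFX} therefore equals $Y_\vartheta X_1$ up to a residual term, where $X_1\in\Pc$ also satisfies \eqref{eq:WFX}. Consequently,
\[
\re^{\ri\zeta\cdot x}X=\zeta_1^{-1}\Big([Z,\re^{\ri\zeta\cdot x}X_1]-\re^{\ri\zeta\cdot x}[Z,X_1]\Big)+\text{a residual term}.
\]
The same identity applies to $X_1$ and to $[Z,X_1]$. We iterate it $N$ times and multiply by $W$ on both sides. All the powers of $Z$ that appear on the outside are absorbed by $W$, so $W\re^{\ri\zeta\cdot x}XW=O(|\zeta_1|^{-N})$. The sum over $\zeta_1$ is $O(\hbar^{\delta N})$, and $N$ is arbitrary.
\end{proof}

\subsection{Step 5: Applying $W$ between two hyperplanes}

\begin{lemma}[The butterfly algorithm for smooth phases]\label{lem:butterfly}
Let $\phi$ and $a$ be computable functions on $[0,1]^m\times[0,1]^m$, with $\phi$ real. They may depend smoothly and computably on parameters in a compact set. Given $N,\delta>0$, points $y_1,\ldots,y_{I'}$, and weights $c_1,\ldots,c_{I'}$, the sum
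\[
\sum_la(x,y_l)\re^{\ri k\phi(x,y_l)}c_l
\]
can be evaluated at $I$ given points $x$, with error at most $k^{-N}\sum_l|c_l|$, in $O(k^\delta(k^m+I+I'))$ operations. The computed values are linear in the weights.
\end{lemma}

\begin{proof}
Fix integers $L'$ and $r$, and let $B:=\lceil k^{1/L'}\rceil$. At level $t\in\{1,\ldots,L'+1\}$, partition the $x$-cube into cubes $X$ of side $B^{-t}$ and the $y$-cube into cubes $Y$ of side $B^{t-L'-1}$. Each level has $B^{m(L'+1)}$ pairs $(X,Y)$. Let $u_Y(x)$ be the part of the sum with $y_l\in Y$, and let $y_Y$ be the centre of $Y$.

The derivatives of order $r$ of $\re^{-\ri k\phi(x,y_Y)}u_Y(x)$ are bounded by
\[
O\big((1+k\operatorname{side}Y)^r\big)\sum_{y_l\in Y}|c_l|.
\]
Moreover, $(\operatorname{side}X)(1+k\operatorname{side}Y)\leq2/B$. Tensor-product interpolation of this function at $r^m$ nodes of $X$ thus recovers $u_Y$ on $X$ with error $O(B^{-r})\sum_{y_l\in Y}|c_l|$.

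At level $1$ we compute the nodal values of all $u_Y$ directly. At level $t+1$, each $u_Y$ is the sum of $B^m$ functions from level $t$, and we evaluate these at the new nodes by interpolation. At level $L'+1$ there is only one cube $Y$, and we interpolate at the $I$ targets. Each level multiplies the previous errors by at most the Lebesgue constant, and the number of levels is fixed. The final error is therefore $O(B^{-r})\sum_l|c_l|$.

The procedure uses $O(B^{m(L'+2)}+B^mI'+I)$ operations and evaluations of $\phi$ and $a$. Errors in these evaluations are magnified by at most a fixed power of $k$. We conclude by choosing $L'>4m/\delta$ and $r>NL'$.
\end{proof}

For $j=(i,\pm)$, a \emph{$j$-sheet} is a set of $O(k^m)$ points of $[-R-4,R+4]^d$ with a common $i$th coordinate. We write $|\nu|$ for the total variation of a measure $\nu$.

\begin{lemma}[From a sheet to a hyperplane]\label{lem:sheet}
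Let $\tau$ be sufficiently small. Let $X\in\{E_j,\Theta_j\}$, let $X'\in\{E_{j'},\Theta'_{j'}\}$, and let $\nu$ be a measure on a $j$-sheet. Given $N,\delta>0$, the values of $X'WX\nu$ at $I$ points of $B_{R+4}$ lying in a hyperplane can be computed with error at most $\hbar^N|\nu|$ in $O(k^\delta(k^m+I))$ operations.
\end{lemma}

\begin{proof}
Denote the source point by $(s,y)$. Applying $X'$ to \eqref{eq:wkb} and expanding by stationary phase changes only the amplitude. Thus, up to an error of any prescribed order in $\hbar$, the kernel of $X'WX$ is a finite sum of powers of $\hbar$ times integrals
\[
\iiint\re^{\ri(S(t,x,\xi_1,\eta)-s\xi_1-y\cdot\eta)/\hbar}a(t,x,\xi_1,\eta)\,\rd t\,\rd\xi_1\,\rd\eta,
\]
where $a$ is smooth, compactly supported, and vanishes unless $\tau/2<t<3\tau/2$.

At $t=0$ we have $\partial^2_{\xi_1}S=0$ and $\partial_t\partial_{\xi_1}S=-\partial_{\xi_1}p$. The Hessian of the phase in $(t,\xi_1)$ then has determinant $-(\partial_{\xi_1}p)^2$, which is at most $-c_0^2$ on $\Omega_j$. For small $\tau$, this Hessian is therefore nondegenerate on $\supp a$. We take a finite partition of unity and apply stationary or nonstationary phase in $(t,\xi_1)$, with parameters $(x,s,\eta)$ \cite[\S7.7]{Ho:83}. Up to an error of any prescribed order, the kernel becomes a finite sum of powers of $\hbar$ times integrals
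\begin{equation}\label{eq:kernel}
\int_{\RR^m}\re^{\ri(\Phi(x,s,\eta)-y\cdot\eta)/\hbar}\,\widetilde a(x,s,\eta)\,\rd\eta.
\end{equation}
Here $\Phi$ is real, $\widetilde a$ has compact support, and both are smooth and independent of $\hbar$. They are computable, because they are obtained from $\MA$ and $n$ by the operations listed in \S\ref{sec:model}.

Each $\eta$-derivative of the integrand in \eqref{eq:kernel} costs a factor $O(\hbar^{-1})$. By Poisson summation, the trapezoidal rule with spacing $\hbar^{1+\delta'}$ has error $O(\hbar^\infty)$ for any $\delta'>0$. This rule has $O(k^{m+m\delta'})$ nodes. We first use Lemma \ref{lem:butterfly} to evaluate $\int\re^{-\ri y\cdot\eta/\hbar}\rd\nu$ at the nodes. We then use it again to sum over the nodes, with $x$ restricted to the target hyperplane. Taking $\delta'$ small gives the result.
\end{proof}

\subsection{Step 6: The propagation algorithm}

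\begin{proposition}\label{prop:core}
Let $N,\delta>0$. For each $j$, let $\nu_j$ be a measure carried by at most $S$ $j$-sheets. Let $e:=\sum_jE_j\nu_j$ and $|\nu|:=\sum_j|\nu_j|$. For a suitable choice of the lattices $\Gamma_j$, one can compute, in $O((S+\rho)k^{m+\delta})$ operations, a vector $c$ with $O(k^{m+\delta})$ entries such that
\begin{equation}\label{eq:core}
\N{E_j(W\cS c-Ge)}_{H^1_\hbar}+\N{E_j(W\cS c-Ge)}_{L^\infty}\leq\hbar^N|\nu|\quad\text{for all }j.
\end{equation}
The vector $c$ depends linearly on the measures $\nu_j$. Given $c$, the values of $E_jW\cS c$ at $I$ points of a hyperplane can be computed with error at most $\hbar^N|\nu|$ in $O(k^\delta(k^m+I))$ operations.
\end{proposition}

\begin{proof}
We use Steps 4 and 5 with $\delta/4$ in place of $\delta$, where we may assume that $\delta<1$. Let $\mathsf T:=\cM W\cS$, and define
\begin{equation}\label{eq:iter}
c^{(1)}:=\cM We,\qquad c^{(l+1)}:=\mathsf Tc^{(l)},\qquad c:=\ri\tau\sum_{l=2}^J\re^{-\beta l}c^{(l-1)}.
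\end{equation}

\emph{Accuracy.} Let $W_l:=W(QW)^l$, so that $W\cS c^{(l)}=W_le$. Lemma \ref{lem:quad} and the bound $\N Q=O(\hbar^{-d})$ give
\[
W_1=W\chi_2W+O(\hbar^\infty),\qquad W_l=W\chi_2W_{l-1}+\mathcal EW_{l-2}\quad(l\geq2),
\]
where $\mathcal E:=(WQW-W\chi_2W)Q=O(\hbar^\infty)$. Since $\N{W\chi_2}\leq1$ and $J$ is polynomially bounded, induction shows that $\N{W_l}\leq2$ for $l\leq J$. It follows that $W_l=(W\chi_2)^lW+O(\hbar^\infty)$, uniformly for $l\leq J$. We have $e=\chi_1e$ and $\N e=O(\hbar^{-d/2})|\nu|$. Lemma \ref{lem:return} and \eqref{eq:WG} therefore give
\[
\N{\chi_1(W\cS c-Ge)}=O(\hbar^\infty)|\nu|.
\]
Without the factor $\chi_1$, this norm is at most a fixed power of $k$ times $|\nu|$. Since $E_j(1-\chi_1)$ is residual and $E_j$ is smoothing, \eqref{eq:core} holds with $O(\hbar^\infty)$ in place of $\hbar^N$.

\emph{Cost.} Each set $\Gamma_j\cap B_{R+4}$ is a union of $O(k^{\delta/4})$ $j$-sheets. We apply Lemma \ref{lem:sheet} to each pair of source and target sheets. Computing $c^{(1)}$ costs $O(Sk^{m+\delta/2})$ operations. Each of the $O(\rho\log k)$ applications of $\mathsf T$ costs $O(k^{m+3\delta/4})$. The final evaluation is also done by Lemma \ref{lem:sheet}; note that $E_jW\cS c$ vanishes outside $B_{R+1}$.

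\emph{Stability.} We have $\mathsf T^l=\cM W_{l-1}\cS=O(\hbar^{-d})$ on $\ell^\infty$, uniformly for $1\leq l\leq J$. The errors made by Lemma \ref{lem:sheet} in \eqref{eq:iter} are thus magnified by at most a fixed power of $k$. They are negligible when that lemma is applied with a sufficiently large exponent.
\end{proof}

\section{Proof of Theorem \ref{thm:ran}}\label{sec:ran}

Let $h:=\alpha_0\hbar$. For $j=(1,+)$, choose $s$ uniformly in $[-R,R]$ and, independently, $y_0$ uniformly in $[0,h)^m$. Define the random measure
\[
\nu:=2R\,h^m\sum_{y\in y_0+h\ZZ^m}f(s,y)\,\delta_{(s,y)}.
\]
It is carried by a $j$-sheet and requires at most $Ck^m$ values of $f$. By Fubini's theorem,
\begin{equation}\label{eq:mean}
\mathbb E\,E_j\nu=E_jf,\qquad\mathbb E\,\N{f(s,\cdot)}_h^2=\N f^2/(2R).
\end{equation}
By the Cauchy--Schwarz inequality and the trace bound \eqref{eq:trace},
\[
|\langle E_j\nu,v\rangle|=|\langle\nu,E_j^*v\rangle|\leq C\N{f(s,\cdot)}_h\T v.
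\]
Thus $\mathbb E\N{E_j\nu}_*^2\leq C\N f^2$. Combining this with \eqref{eq:Ebound} and the second inequality in \eqref{eq:dual}, we obtain
\begin{equation}\label{eq:var}
\mathbb E\,\N{EGE_j\nu}^2_{H^1_\hbar}\leq C\rho^2\N f^2.
\end{equation}
The constant here is independent of both $k$ and $\tau$.

For each $j$, let $\nu_j$ be the average of $S$ independent copies of the corresponding measure $\nu$, and let $e:=\sum_jE_j\nu_j$. Variances add in a Hilbert space, so \eqref{eq:mean} and \eqref{eq:var} give
\[
\mathbb E\,\N{EGe-EGEf}^2_{H^1_\hbar}\leq CS^{-1}\rho^2\N f^2.
\]
We compute $c$ by Proposition \ref{prop:core} and set $\widetilde u:=\hbar EW\cS c$. By the Cauchy--Schwarz inequality and \eqref{eq:mean}, $\mathbb E|\nu_j|^2\leq C\N f^2$. Hence, by \eqref{eq:EGE} and \eqref{eq:core},
\[
\Big(\mathbb E\,\N{u-\widetilde u}^2_{H^1_k(B_R)}\Big)^{1/2}\leq C\big(\tau+S^{-1/2}+\hbar^N\big)\rho\N f.
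\]
We obtain \eqref{eq:ran} by taking $\tau$ to be a small multiple of $\eps$ and $S$ a large multiple of $\eps^{-2}$. At most $CSk^m$ values of $f$ are used. The operation count and Part (iii) follow from Proposition \ref{prop:core}.\qed

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

The proof has two ingredients: Proposition \ref{prop:core}, and a linear-cost procedure that recovers a one-way wave on the whole grid from its values on a sparse set of grid planes.

Let $h:=\alpha\hbar$ with $0<\alpha\leq\alpha_0$. Let $\delta_0:=1/(4(m+2))$, and let $\ell$ be the largest power of $2$ with $\ell\leq\hbar^{-\delta_0}$. For $j=(i,\pm)$, define
\[
\cG:=h\ZZ^d\cap[-R-1,R+1]^d,\qquad\cG_j:=\big\{x\in h\ZZ^d\cap[-R-2,R+2]^d:x_i\in\ell h\ZZ\big\},
\]
and let $\N w^2_\cG:=h^d\sum_{x\in\cG}|w(x)|^2$. The set $\cG_j$ is a union of $O(k^{1-\delta_0})$ $j$-sheets.

\begin{lemma}[Prolongation at linear cost]\label{lem:prolong}
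Given $\alpha\in(0,\alpha_0]$ and $\eps'>0$, there is a linear map $\cP_j:\mathbb C^{\cG_j}\to\mathbb C^\cG$, with polynomially bounded norm, such that $\cP_j$ and its Euclidean adjoint $\cP_j^*$ can be constructed and applied in $O(k^d)$ operations, and
\[
\big\|\cP_j\big(Xv|_{\cG_j}\big)-Xv\big\|_\cG\leq\eps'\T v\quad\text{for all }X\in\{E_j,E_j^*\}\text{ and }v\in H^2.
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\alpha$. Since $(1-\Pi)X$ is residual, we may replace $Xv$ by the function $w=\Pi Xv$ of Lemma \ref{lem:trace}.

\emph{(a) Restricting the one-way equation to the lattice.}
Let $\check\lambda(x,z):=(2\pi)^{-m}\int\re^{\ri z\cdot\eta}\lambda(x,\eta)\,\rd\eta$. This function and its $x$-derivatives are Schwartz in $z$, uniformly in $x$. The function $y'\mapsto\check\lambda(s,y,(y-y')/\hbar)w(s,y')$ has frequencies at most $2(\Xi+1)/\hbar<2\pi/h$, so the trapezoidal rule integrates it exactly. Therefore
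\[
\big(\Lambda(s)w(s)\big)(y)=\alpha^m\sum_{y'\in h\ZZ^m}\check\lambda\Big(s,y,\frac{y-y'}\hbar\Big)w(s,y').
\]
We regard \eqref{eq:oneway} as an equation in $\ell^2(h\ZZ^m)$, with $\Lambda(s)$ given by this matrix. By \eqref{eq:lat},
\begin{equation}\label{eq:intwr}
\int\big(\N{w(s)}_h^2+\N{r(s)}_h^2\big)\,\rd s\leq C\T v^2.
\end{equation}

\emph{(b) Freezing the coefficients.}
Let $\omega_a$, $a\in\ZZ^m$, be the multilinear hat functions of the grid $\hbar^{1/2}\ZZ^m$, and let $1_a$ be the indicator function of $\supp\omega_a$. Consider a slab $\mathcal I=[s_0,s_0+\ell h)$ with $s_0\in\ell h\ZZ$, and let $x_a:=(s_0,\hbar^{1/2}a)$.

Let $\Lambda_a$ be the convolution on $h\ZZ^m$ with kernel $\alpha^m\check\lambda(x_a,\cdot/\hbar)$. Its symbol is the real function $\theta\mapsto\lambda(x_a,\theta/\alpha)$ on $[-\pi,\pi]^m$, which is supported in $|\theta|\leq1$. The function $w_a:=\omega_aw$ satisfies
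\[
-\ri\hbar\partial_sw_a-\Lambda_aw_a=e_a:=\hbar\omega_ar+(\omega_a\Lambda-\Lambda_a\omega_a)w.
\]
With $z:=(y-y')/\hbar$, the $(y,y')$ entry of $\omega_a\Lambda-\Lambda_a\omega_a$ is
\[
\alpha^m\Big[\omega_a(y)\big(\check\lambda(s,y,z)-\check\lambda(x_a,z)\big)+\big(\omega_a(y)-\omega_a(y')\big)\check\lambda(x_a,z)\Big].
\]
For $s\in\mathcal I$, this is bounded by $C\hbar^{1/2}(1+|z|)^{-m-1}(1_a(y)+1_a(y'))$. Young's inequality and the bounded overlap of the supports give
\[
\sum_a\N{e_a(s)}_h^2\leq C\hbar\big(\N{w(s)}_h^2+\N{r(s)}_h^2\big).
\]
The operator $V_a:=\exp(\ri\alpha\Lambda_a)$ is unitary. By Duhamel's formula, for integers $0\leq t<\ell$,
\begin{equation}\label{eq:frozen}
\sum_a\N{w_a(s_0+th)-V_a^tw_a(s_0)}_h^2\leq C\,\frac{\ell h}{\hbar}\int_{\mathcal I}\big(\N{w(s)}_h^2+\N{r(s)}_h^2\big)\,\rd s.
\end{equation}

\emph{(c) Short filters.}
Let $\eps''\in(0,1)$, and let $l\geq0$ with $2^l<\ell$. The derivatives of order at most $m+1$ of the symbol of $V_a^{2^l}$ are bounded by $C2^{l(m+1)}$. The Fourier coefficients of this symbol with an index larger than $r$ in modulus therefore have absolute sum at most $C2^{l(m+1)}/r$. The error in trigonometric interpolation of degree $r$ in each variable is at most twice this sum.

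Let $V_{a,l}$ be the convolution whose symbol is the interpolant of degree $r_l:=\lceil C'2^{l(m+2)}/\eps''\rceil$. If $C'$ is large, then
\[
\N{V_{a,l}-V_a^{2^l}}\leq\eps''2^{-l-2}.
\]

\emph{(d) Bisection.}
Let $g_a(0):=w_a(s_0)$. For decreasing $l$, and for each multiple $t$ of $2^{l+1}$ in $[0,\ell)$, let
\[
g_a(t+2^l):=V_{a,l}\,g_a(t).
\]
The output of $\cP_j$ on the plane $s=s_0+th$ is defined to be $\sum_ag_a(t)$. We use only the slabs and hat functions that meet $\cG$, so the input is needed only on $\cG_j$.

Each $g_a(t)$ involves at most one filter from each level $l$. Since $\prod_l(1+\eps''2^{-l-2})\leq1+\eps''$,
\begin{equation}\label{eq:tree}
\N{g_a(t)-V_a^tw_a(s_0)}_h\leq\eps''\N{w_a(s_0)}_h.
\end{equation}
The same estimate shows that $\cP_j$ is polynomially bounded.

The support of $g_a(t)$ lies within a distance $O(h\sum_lr_l)=O(\hbar\ell^{m+2})=O(\hbar^{3/4})$ of $\supp\omega_a$. For small $\hbar$, the functions $g_a(t)-w_a(s_0+th)$ thus have boundedly overlapping supports. We multiply \eqref{eq:frozen} and the square of \eqref{eq:tree} by $h$, and sum over all the indices and over the $O(1/(\ell h))$ slabs. By \eqref{eq:intwr} and \eqref{eq:trace},
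\[
\big\|\cP_j(w|_{\cG_j})-w\big\|_\cG^2\leq C\big(\ell^2\hbar+(\eps'')^2\big)\T v^2.
\]
Since $\ell^2\hbar\to0$, the required bound follows by taking $\eps''$ small.

\emph{(e) Cost.}
Each array $g_a(t)$ has $O(\hbar^{-m/2})$ entries, and $r_l=O(\hbar^{-1/4})$. We apply $V_{a,l}$ by cutting the array into blocks of side $r_l$, convolving each block by the fast Fourier transform, and adding the results. This costs $O(\hbar^{-m/2}\log r_l)=O(\hbar^{-m/2}(l+1))$ operations. Computing the filter takes one further transform of size $O(r_l^m)$, which costs no more.

Level $l$ involves $\ell\,2^{-l-1}$ convolutions. The cost for one slab and one index $a$ is therefore
\[
O\Big(\ell\,\hbar^{-m/2}\sum_{l\geq0}(l+1)2^{-l}\Big)=O(\ell\,\hbar^{-m/2}).
\]
There are $O(k/\ell)$ slabs and $O(\hbar^{-m/2})$ indices $a$, so the total is $O(k^d)$. The adjoint is applied at the same cost by running the steps in reverse order with the adjoint filters.
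\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
We may assume that $\delta<\delta_0$. We use Lemma \ref{lem:prolong} with $\eps':=\alpha^2$, where $\alpha$ is chosen below. The constants $C$ in this proof are independent of $\tau$ and $\alpha$.

\emph{Compressing the source.}
Let $\mathbf f\in\mathbb C^\cG$ be the vector of cell averages of $f$, so that $\N{\mathbf f}_\cG\leq\N f$. Define
\[
\nu_j:=h^d\sum_{x\in\cG_j}(\cP_j^*\mathbf f)(x)\,\delta_x,\qquad e:=\sum_jE_j\nu_j.
\]
Given $v\in H^2$, let $w:=E_j^*v$. Then
\[
\langle E_j(f-\nu_j),v\rangle=\langle f,w-I_0w\rangle+h^d\sum_{x\in\cG}\mathbf f(x)\,\overline{\big(w-\cP_j(w|_{\cG_j})\big)(x)}.
\]
By \eqref{eq:interp}, \eqref{eq:Ebound}, and Lemma \ref{lem:prolong}, we conclude that $\N{Ef-e}_*\leq C\alpha\N f$. We now choose $\alpha\leq\tau$ so small that the third inequality in \eqref{eq:dual} gives $\T{G(Ef-e)}\leq\tau\rho\N f$. Since $Ef=\chi_1Ef$, the first inequality in \eqref{eq:dual}, together with \eqref{eq:Ebound} and \eqref{eq:EGE}, implies that
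\begin{equation}\label{eq:detmid}
\T{Ge}\leq C\rho\N f,\qquad\N{ku-EGe}_{H^1_\hbar(B_R)}\leq C\tau\rho\N f.
\end{equation}

\emph{Propagating.}
We use Proposition \ref{prop:core} to compute the values of $E_jGe$ on $\cG_j$ for each $j$. Both the sources and the targets lie on $O(k^{1-\delta_0})$ sheets, so this costs $O(k^{d-\delta_0+\delta}+\rho k^{m+\delta})$ operations. The quantities $|\nu_j|/\N f$ and $\N{\cP_j}$ are polynomially bounded. The errors in this step are therefore negligible if $N$ is large.

\emph{Filling in the grid.}
We apply $\cP_j$ to these values and sum over $j$. By Lemma \ref{lem:prolong} and \eqref{eq:detmid}, the resulting vector $\mathbf v$ satisfies $\N{\mathbf v-EGe}_\cG\leq C\alpha^2\rho\N f$. Let $\widetilde u:=\hbar I_1\mathbf v$. The inverse inequality $\N{I_1\mathbf w}_{H^1_\hbar(B_R)}\leq C\alpha^{-1}\N{\mathbf w}_\cG$, together with \eqref{eq:interp} and \eqref{eq:Ebound}, gives
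\[
\N{k\widetilde u-EGe}_{H^1_\hbar(B_R)}\leq C\alpha\rho\N f.
\]
By \eqref{eq:detmid}, $\N{u-\widetilde u}_{H^1_k(B_R)}\leq C\tau\rho\N f$, and we take $\tau$ to be a small multiple of $\eps$. The first and third steps cost $O(k^d)$ operations.
\end{proof}

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

Fix a cube $D$ of side $a_0$ such that the concentric cube of side $3a_0$ lies in $B_R\setminus\overline{B_{R_0}}$. Let $\psi$ be a real smooth function, compactly supported in the larger cube, with $\psi=1$ on $D$.

For each $\zeta'\in(2\pi/a_0)\ZZ^m$ with $|\zeta'|\leq k/2$, let $\zeta_1$ be a point of $(2\pi/a_0)\ZZ$ nearest to $(k^2-|\zeta'|^2)^{1/2}$. Let $\cZ$ be the set of these vectors $\zeta=(\zeta_1,\zeta')$. Then $|\cZ|\sim k^m$ and $\big||\zeta|^2-k^2\big|\leq Ck$ on $\cZ$. The functions $\phi_\zeta:=a_0^{-d/2}\re^{\ri\zeta\cdot x}$ are orthonormal on every translate of $D$.

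\begin{lemma}[The solution determines $\sim k^{d-1}$ Fourier coefficients of the source]\label{lem:coeff}
There is a linear map $\mathcal L:H^1_k(B_R)\to\ell^2(\cZ)$, bounded uniformly in $k$, such that $\mathcal Lu=(\langle f,\phi_\zeta\rangle)_{\zeta\in\cZ}$ whenever $f$ is supported in $D$.
\end{lemma}

\begin{proof}
Let $(\mathcal Lv)_\zeta:=-\langle v,(\Delta+k^2)(\psi\phi_\zeta)\rangle$. The formula for $\mathcal Lu$ follows by integration by parts, because $\MA=\MI$ and $n=1$ on $\supp\psi$. We have
\[
(\Delta+k^2)(\psi\phi_\zeta)=\big((k^2-|\zeta|^2)\psi+2\ri\zeta\cdot\nabla\psi+\Delta\psi\big)\phi_\zeta.
\]
Bessel's inequality on $3^d$ translates of $D$ then gives $\N{\mathcal Lv}_{\ell^2}\leq Ck\N v_{L^2(B_R)}$.
\end{proof}

\begin{proof}[Proof of Part (i) of Theorem \ref{thm:low}]
Run the algorithm with $f=0$, and let $\mathcal U$ be the union of the sets it queries. If it makes fewer than $\frac12|D|(k/L)^d$ queries, then $|D\setminus\mathcal U|\geq|D|/2$. Choose $\zeta\in\cZ$ and let $f:=1_{D\setminus\mathcal U}\,\phi_\zeta$. Then $\langle f,\phi_\zeta\rangle=\N f^2\geq\N f/\sqrt2$, so $\N u_{H^1_k(B_R)}\geq c\N f$ by Lemma \ref{lem:coeff}. The algorithm returns the same output for $f$ and $-f$. Its error is therefore at least $c\N f$ for one of them, which contradicts \eqref{eq:goal} if $\eps_0<c$.
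\end{proof}

\begin{proof}[Proof of Part (ii) of Theorem \ref{thm:low}]
Divide $D$ into $N_c:=\lceil2a_0k\rceil^d$ equal cubes. Let $f$ vanish outside $D$ and take the constant value
\[
f_x:=\sum_{\zeta\in\cZ}z_\zeta\re^{\ri\zeta\cdot x}+g_x
\]
on the cube with centre $x$. Here the $z_\zeta$ and $g_x$ are independent centred complex Gaussians with variances $|\cZ|^{-1}$ and $1$, respectively. Then $\mathbb E\N f^2=2|D|$. We average the error bound over this distribution and then fix the random choices of the algorithm. This gives a deterministic algorithm with $\mathbb E\N{u-\widetilde u}^2_{H^1_k(B_R)}\leq C\eps^2$.

The vectors $(\re^{\ri\zeta\cdot x})_x$, $\zeta\in\cZ$, are orthogonal. Integrating over the cubes therefore gives
\[
\langle f,\phi_\zeta\rangle=a_0^{d/2}\sigma_\zeta(z_\zeta+\widehat g_\zeta),\qquad\widehat g_\zeta:=N_c^{-1}\sum_xg_x\re^{-\ri\zeta\cdot x}.
\]
The factor $\sigma_\zeta$ is a product of $d$ numbers $\sin(t)/t$ with $|t|\leq1/2$, so it is bounded below. Also $\mathbb E\sum_\zeta|\widehat g_\zeta|^2=|\cZ|/N_c\leq C/k$. By Lemma \ref{lem:coeff}, the estimate $\widetilde z_\zeta:=a_0^{-d/2}\sigma_\zeta^{-1}(\mathcal L\widetilde u)_\zeta$ satisfies
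\begin{equation}\label{eq:zupper}
\mathbb E\,|z-\widetilde z|^2\leq C(\eps^2+k^{-1}).
\end{equation}

Suppose that the algorithm makes at most $N_q$ queries. Each query meets a bounded number of cubes, so we may assume that the algorithm is told the values $f_x$ on $N'\leq C_LN_q$ distinct, adaptively chosen cubes. Each choice depends only on values already seen. The conditional distribution of $z$ is therefore the same as if these cubes had been fixed in advance. It is Gaussian with covariance $(|\cZ|\,\MI+\mathsf V^*\mathsf V)^{-1}$, where $\mathsf V$ is the $N'\times|\cZ|$ matrix with entries $\re^{\ri\zeta\cdot x}$.

Since $\operatorname{tr}\mathsf V^*\mathsf V=N'|\cZ|$, the inequality between the harmonic and arithmetic means shows that this covariance has trace at least $|\cZ|/(|\cZ|+N')$. The trace is a lower bound for the conditional mean-square error of any estimate of $z$. Comparing with \eqref{eq:zupper}, we obtain
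\[
\frac{|\cZ|}{|\cZ|+C_LN_q}\leq C(\eps^2+k^{-1}).
\]
For small $\eps_0$ and large $k_0$, this implies that $N_q\geq ck^m/(\eps^2+k^{-1})$, as required.
\end{proof}

\section{Proofs of Theorem \ref{thm:rough} and Corollary \ref{cor:pw}}\label{sec:rough}

Let $K$ and $K_q$ be the maps $f\mapsto ku|_{B_R}$ for \eqref{eq:H} and \eqref{eq:Hq}, respectively. Both have norm at most $\rho_0$ from $L^2(B_R)$ to $H^1_\hbar(B_R)$. Treating $kqu$ as a source gives
\begin{equation}\label{eq:LS}
K_q=K+KqK_q=K+K_qqK.
\end{equation}
By the symmetry of the outgoing Green's function, the $L^2$ adjoint of $K$ is $K^*g=\overline{K\overline g}$.

\begin{proof}[Proof of Theorem \ref{thm:rough}]
By \eqref{eq:LS}, the operator $T:=1-qK$ on $L^2(B_R)$ has inverse $1+qK_q$, and $K_q=KT^{-1}$. Let $t:=(1+\rho_0^2)^{-2}$. Then $\N T,\N{T^{-1}}\leq t^{-1/2}$, so $0\leq1-tT^*T\leq1-t^2$. Hence
\[
K_q=t\,K\sum_{l\geq0}(1-tT^*T)^l\,T^*,
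\]
and the series converges geometrically, uniformly in $k$ and $q$. We truncate it with error at most $\eps/2$ and expand the products. This gives a linear combination of products of $K$, $K^*$, $q$, and $\overline q$, each with leftmost factor $K$. The number of products, their lengths, and their coefficients depend only on $\eps$ and $\rho_0$.

We apply each product to $f$ from right to left. Each factor $K$ or $K^*$ is replaced by an independent run of the algorithm of Theorem \ref{thm:ran} with tolerance $\eps_1$, conjugating the input and output in the case of $K^*$. Conditionally on the earlier runs, the input to a run is a fixed element of $L^2(B_R)$, so \eqref{eq:ran} applies. By induction on the number of factors, the root-mean-square error for the product is $O(\eps_1)\N f$ in $H^1_\hbar(B_R)$. We choose $\eps_1$ so that the sum of these errors is at most $\eps\N f/4$.

By the construction in \S\ref{sec:ran}, each run needs its input only at $O(k^m)$ points on $O(1)$ hyperplanes. This input is a product of powers of $q$ and $\overline q$ with either $f$ or the previous output. By Part (iii) of Theorem \ref{thm:ran}, it can be evaluated at these points using $O(k^m)$ values of $f$ and $q$ and $O(k^{m+\delta})$ operations. Each run depends linearly on the sampled values, with norm at most a fixed power of $k$. The evaluation errors are therefore negligible if the exponent in Part (iii) is large. Finally, the output is a linear combination of outputs of Theorem \ref{thm:ran}, and so has the same form.
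\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pw}]
(i) Let $\chi\in C_c^\infty(B_R)$ equal one near $\overline{B_{R_0}}$. The function $u-(1-\chi)u^I$ is the outgoing solution of \eqref{eq:Hq} with $f=-[\Delta,\chi]u^I$, and $\N f\leq Ck$. By Theorem \ref{thm:rough}, it suffices to show that $\N u_{L^2(B_R)}\geq c$.

Let $g\in C_c^\infty(B_{R_0})$ with $\int g=1$, and let $v$ be the outgoing solution of $(\Delta+k^2)v=-g\,\overline{u^I}$. The free resolvent bound gives $\N{[\Delta,\chi]v}\leq C$. Since $\int u^I(\Delta+k^2)(\chi v)=0$, we have $\int u^I[\Delta,\chi]v=1$. Outside $B_{R_0}$, both $u-u^I$ and $v$ are outgoing solutions of the free equation, so Green's identity gives $\int(u-u^I)[\Delta,\chi]v=0$. Hence $\int u\,[\Delta,\chi]v=1$, and the lower bound follows.

(ii) For small $t$, the operator $K_q$ exists by a Neumann series, and $K_q=K+O(t)$ by \eqref{eq:LS}. The solution is $u_q=u^I+K_q(qu^I)$ on $B_R$. We choose $D$ and $\psi$ as in \S\ref{sec:low}, but now inside $B_{R_0}$.

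Let $\mathcal U$ be the union of the sets queried when $q=0$. If there are fewer than $\frac12|D|(k/L)^d$ queries, then $|D\setminus\mathcal U|\geq|D|/2$. Testing the equation against $\psi u^I$, as in Lemma \ref{lem:coeff}, gives $\N{K(1_{D\setminus\mathcal U}u^I)}\geq c$. For $q_\pm:=\pm t\,1_{D\setminus\mathcal U}$ and small $t$, it follows that
\[
\N{u_{q_+}-u_{q_-}}_{H^1_\hbar(B_R)}\geq2ct-Ct^2\geq ct,\qquad\N{u_{q_\pm}}_{H^1_\hbar(B_R)}\leq C.
\]
The algorithm returns the same output for $q_+$ and $q_-$. Its relative error is therefore at least $ct/(2C)$ for one of them.
\end{proof}

\end{document}
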